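\documentclass[12pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\MT}{{\rm MT}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Cor}{{\rm Cor}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
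\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\fq}{F^\ast_\q}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\arr}{\rightarrow}
\newcommand{\larr}{\longrightarrow}

\begin{document}

\title[General linear groups and the $K(\pi,1)$ conjecture]
{Homology of general linear groups and the $K(\pi,1)$ conjecture for mixed Tate motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an infinite field $F$, we show that every rational motivic cohomology class of
$F$ comes from the $1$-minimal model of the motivic cochain algebra. This is the
surjectivity half of the $K(\pi,1)$ conjecture, in all weights. We prove the
injectivity half up to weight seven. We also construct, in all weights and degrees,
Chern classes from the $K$-groups of $F$ to the cohomology of the Goncharov Lie
coalgebra.
\end{abstract}
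\maketitle

\section*{Introduction}

Much of what is known about the $K$-groups of an arbitrary field has been read off
from the homology of general linear groups of small rank. For an infinite field $F$,
Suslin identified $K_n^M(F)$ with the cokernel of
$H_n(\GL_{n-1}(F),\z)\arr H_n(\GL_n(F),\z)$ \cite{suslin1984}, and he related
$K_3(F)^{\rm ind}$ to $H_3(\GL_2(F),\z)$ and to the Bloch group \cite{suslin1991}.
For a ring $R$ with many units, Mirzaii showed that the kernel of
$H_3(\GL_2(R),\z)\arr H_3(\GL_3(R),\z)$ is killed by $2$, and deduced that
$K_3(R)^{\rm ind}$ and $H_3(\SL_2(R),\z)_{R^\ast}$ agree after inverting $2$
\cite{mirzaii2012}. For fields and with rational coefficients, the outcome in weight
two is the exact sequence
\[
0\arr H^1(F,\q(2))\arr \mathfrak{p}(F)_\q \arr \ext^2\fq \arr H^2(F,\q(2))\arr 0.
\]
Here $\mathfrak{p}(F)$ is the pre-Bloch group, and the motivic cohomology group
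$H^i(F,\q(n))$ is the weight $n$ part of $K_{2n-i}(F)_\q$.

Two conjectures say what should replace this sequence in higher weights. The first
goes back to Beilinson. The Beilinson--Soul\'e conjecture asserts that
$H^i(F,\q(n))=0$ for $i\le 0<n$. When it holds for $F$, there is an abelian category
$\MT(F)$ of mixed Tate motives \cite{levine1993}, and the \emph{$K(\pi,1)$ conjecture}
predicts that the natural maps
\[
\Ext^i_{\MT(F)}(\q(0),\q(n))\larr H^i(F,\q(n))
\]
are isomorphisms \cite{bloch-kriz1994}, \cite{kriz-may1995}, \cite{levine2005}.

This prediction can be stated without assuming any vanishing. Let $\cN$ be the
commutative dg algebra which computes $\bigoplus_n H^\ast(F,\q(n))$. Let $\cM\arr\cN$
be its $1$-minimal model, built by adjoining free generators of degree at most one
(Section \ref{algebras}). We get maps
\[
\theta^{i,n}: H^i(\cM(n))\larr H^i(F,\q(n)),
\]
which by construction are bijective for $i\le 1$ and injective for $i=2$. Under the
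Beilinson--Soul\'e conjecture they are the maps from $\Ext$ groups above. In this
article the $K(\pi,1)$ conjecture means that all $\theta^{i,n}$ are bijective.

The second conjecture, due to Goncharov, asks for an explicit Lie coalgebra of
polylogarithms whose cohomology is motivic cohomology \cite{goncharov1994},
\cite{goncharov1995}. Kupers, Rudenko and Sierra have proposed a candidate, the
\emph{Goncharov Lie coalgebra} $\cG$. It is defined through the homology of the groups
$\GL_n(F)$, and they give generators and relations for it \cite{krs1}.

For number fields the first conjecture follows from Borel's theorem, and the second is
treated in \cite{krs2}. For general fields, as far as we know, the previous results
concern small weights or the two top degrees. Weight two is the sequence above.
Comparison theorems with polylogarithmic complexes were proved in weight three by
Kupers, Rudenko and Sierra \cite{krs1}, and in degree $n-1$, in characteristic zero, by
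Bolbachan \cite{bolbachan}. Maps from $K$-theory to polylogarithmic complexes were
constructed in weight three by Goncharov \cite{goncharov1995} and in weight four by
Goncharov and Rudenko \cite{goncharov-rudenko}. In degree one, the rank spectral
sequence of Rognes \cite{rognes1992} gives a map $K_{2n-1}(F)\arr\cG_n$ in every weight.

Our main result, Theorem \ref{main}, says that for every infinite field
\[
\begin{array}{l}
\vspace{1.5mm}
\theta^{i,n}\ \text{is surjective for all $i$ and $n$},\\
\theta^{i,n}\ \text{is injective unless}\ 3\le i\le n-5.
\end{array}
\]
So the $K(\pi,1)$ conjecture holds in all weights $n\le 7$. In every weight it holds
for $i\le 2$ and for $i\ge n-4$. Furthermore, Goncharov's freeness conjecture implies it
in full (Corollary \ref{consequences}). We do not prove injectivity for $3\le i\le n-5$,
and we prove nothing about Beilinson--Soul\'e vanishing.

Along the way we construct natural homomorphisms
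\[
\ch_n^\cG: K_{2n-i}(F)\larr H^i(\cG)_n
\]
for all $n$ and $i$, through which the regulators factor (Theorem \ref{goncharov}).
If $F$ satisfies the Beilinson--Soul\'e conjecture, they make $H^i(F,\q(n))$ a direct
summand of $H^i(\cG)_n$.

The idea is to study the universal algebra $\cU$ in which $F$-vector spaces have Chern
classes. The essential input is the vanishing theorem of Galatius, Kupers and
Randal-Williams for the $E_\infty$-homology of general linear groups \cite{gkrw}. It
implies that $\cU$ is generated in degrees at most one, apart from one harmless class.
The motivic Chern classes therefore lift to $\cM$, and since the Chern character is a
rational isomorphism, this gives surjectivity. For injectivity we show that the lift
respects multiplication by scalar matrices, the operation which Mirzaii used in rank two
to bound his kernel.

\subsection*{Notation}
Throughout, $F$ is an infinite field and $\fq=F^\ast\otimes\q$. Mapping spaces, limits,
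fibres and tensor products of algebras or modules are derived. We use the language of
\cite{lurie}.

A \emph{graded algebra} is a commutative dg $\q$-algebra $A=\bigoplus_{n\ge 0}A(n)$,
graded by weight, with $A(0)=\q$ and $H^i(A(n))=0$ for $i>2n$. We put
$A\wt{n}=A(n)[2n]$, so that
\[
\pi_d A\wt{n}=H^{2n-d}(A(n)).
\]
The algebra $\bigoplus_n A\wt{n}$ is connective. Hence we may also regard it as a
connective $E_\infty$-algebra or as a simplicial commutative $\q$-algebra, and $A\wt{n}$
as a space. The word ``degree'' always refers to the cohomological degree in $A(n)$.

We call $A$ \emph{connected} if $H^i(A(n))=0$ for $i\le 0<n$. For a Lie coalgebra
$L=\bigoplus_{n\ge1}L_n$, we write $C(L)$ for its Chevalley--Eilenberg algebra, with $L$
in degree one, and $H^i(L)_n$ for $H^i(C(L)(n))$.

\section{Algebras generated in degrees at most one}\label{algebras}

In this section we collect some elementary facts on minimal models.

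Every graded algebra $B$ has a minimal model. It is free on graded vector spaces
$V(1),V(2),\dots$, and $dV(n)\subseteq B_{\le n-1}$, where $B_{\le n}$ denotes the
subalgebra generated by $V(1),\dots,V(n)$. We have $V(n)\simeq H^\ast(QB(n))$. Here $Q$
is the functor of derived indecomposables, left adjoint to the trivial square-zero
extension $M\mapsto\q\oplus M$.

For any $A$, the space $\Map(B,A)$ is the limit of the spaces $\Map(B_{\le n},A)$, and
there are fibre sequences
\begin{equation}\label{cells}
\Map(B_{\le n},A)\arr \Map(B_{\le n-1},A)\arr \Map(V(n)[-1],A(n)),
\end{equation}
the last term being a space of maps of complexes. We say that $B$ is \emph{generated in
degrees $\le 1$} if all $V(n)$ lie in degrees $\le 1$.

\begin{lem}\label{lifting}
Suppose that $V(n)$ lies in degrees $\le 1$ for every $n\ge 2$. Let $A\arr A'$ be a map of
graded algebras whose fibre $\Phi$ satisfies $\Phi(1)\simeq 0$ and $H^i(\Phi)=0$ for
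$i\le 2$. Then
\[
\Map(B,A)\larr\Map(B,A')
\]
is an equivalence.
\end{lem}
\begin{proof}
We prove this for $B_{\le n}$ by induction on $n$. For $n=1$ it holds because
$A(1)\simeq A'(1)$. Let $n\ge2$. The complex $V(n)[-1]$ lies in degrees $\le 2$, so
$\Map(V(n)[-1],\Phi(n))$ is contractible. Thus
\[
\Map(V(n)[-1],A(n))\larr\Map(V(n)[-1],A'(n))
\]
is an inclusion of connected components. Now compare the sequences \eqref{cells} for $A$
and for $A'$.
\end{proof}

\begin{lem}\label{quotient}
Let $B$ be generated in degrees $\le 1$, and put $L(B)_n=H^1(QB(n))$. Then $L(B)$ is a Lie
coalgebra, and there is a map $B\arr C(L(B))$ such that
\[
\Map(C(L(B)),A)\simeq \Map(B,A)
\]
for every connected $A$. The Lie coalgebra and the map are natural in $B$.
\end{lem}
\begin{proof}
In the minimal model, let $J$ be the ideal generated by the generators of degree $\le 0$.
The differential of such a generator is decomposable and has degree $\le 1$, while a
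product of at least two generators of degree one has degree $\ge 2$. Hence $dJ\subseteq J$.
The quotient by $J$ is the exterior algebra on $L(B)$ with a quadratic differential, so it
is the Chevalley--Eilenberg algebra of a Lie coalgebra structure on $L(B)$.

The cofibre of $QB\arr QC(L(B))$ has cohomology only in degrees $\le -1$. So $C(L(B))$ is
obtained from $B$ by adjoining spaces of generators $W(n)$ in degrees $\le -1$. For connected
$A$ the spaces $\Map(W(n)[-1],A(n))$ are contractible, and the relative form of
\eqref{cells} gives the equivalence. Naturality follows, since $C(L(B))$ is itself connected.
\end{proof}

Now let $\cN$ be the graded algebra with $\cN(n)=R\Gamma(F,\q(n))$. Recall that
$\cN(1)\simeq\fq[-1]$, that $H^i(F,\q(n))=0$ for $i>n$, and that
$H^n(F,\q(n))\simeq K_n^M(F)_\q$ as rings \cite{mvw}.

The \emph{$1$-minimal model} $\cM\arr\cN$ is constructed weight by weight, starting from
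$\cM_{\le0}=\q$. Given $\cM_{\le n-1}\arr\cN$, let $D$ be the cone of
$\cM_{\le n-1}(n)\arr\cN(n)$. Adjoin the free generators $\bigoplus_{i\le 1}H^i(D)$ in weight
$n$. Their differentials and their images in $\cN$ are the two components of representing
cocycles in $D$. This replaces the cone in weight $n$ by $\tau^{\ge2}D$. Therefore the fibre
$\Phi$ of $\cM\arr\cN$ satisfies
\begin{equation}\label{fibre}
\Phi(1)\simeq 0,\qquad H^i(\Phi)=0\ \text{ for } i\le 2.
\end{equation}
We put
\[
\cL:=L(\cM),\qquad \Lambda:=\cM_{\le1}=\ext^\ast\fq .
\]
Then $\cM\arr\cN$ is a map of $\Lambda$-algebras. Note that $\cM(n)$ lies in degrees $\le n$.

If $F$ satisfies the Beilinson--Soul\'e conjecture, then by induction only generators of
degree one are adjoined, and $\cM=C(\cL)$. In this case $\MT(F)$ is the category of finite
dimensional graded $\cL$-comodules, and $\theta^{i,n}$ is the natural map from
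$\Ext^i_{\MT(F)}(\q(0),\q(n))$ to $H^i(F,\q(n))$ \cite[Part IV]{kriz-may1995},
\cite{levine2005}.

\section{The universal Chern classes}

By a \emph{graded monoid} we mean an $E_\infty$-space $\coprod_{m\ge0}X_m$, graded by rank,
with $X_0$ contractible. The example which interests us is
\[
\bR=\coprod_{m\ge0}B\GL_m(F),
\]
under direct sum. Its group completion is the $K$-theory spectrum $K(F)$.

A graded algebra $A$, viewed as a simplicial commutative ring, gives two graded monoids. The
first, $\bM(A)$, has $\bM(A)_m=A\wt{m}$ for $m\ge1$, with the product of $A$. The second
consists of monic polynomials,
\[
\bP(A)_m=\{z^m+c_1z^{m-1}+\dots+c_m \mid c_i\in A\wt{i}\}
=A\wt{1}\times\dots\times A\wt{m},
\]
with the product of polynomials. Both constructions are applied in each simplicial degree.

A \emph{theory of Chern classes with values in $A$} is a map of graded monoids
\[
c:\bR\larr\bP(A).
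\]
This expresses, coherently, the Whitney formula and the vanishing of the Chern classes above
the rank.

Put $\hat A=\prod_{n\ge0}A\wt{n}$. Writing formally $f=\prod_k(z+x_k)$, define
\[
\ch:\bP(A)\larr\hat A,\qquad f\mapsto\sum_k e^{x_k}.
\]
Each component of $\ch(f)$ is a rational polynomial in the coefficients of $f$, and
$\ch(fg)=\ch(f)+\ch(g)$. So a theory $c$ induces a map of spectra $\ch^c:K(F)\arr\hat A$, and
hence homomorphisms
\[
\ch^c_n:K_{2n-i}(F)\larr H^i(A(n)).
\]
These are natural in the pair $(A,c)$.

The functors $\bM$ and $\bP$ preserve limits and filtered colimits, as one sees on underlying
spaces. So they have left adjoints. The left adjoint of $\bM$ is the functor of rational chains.
It takes $\bR$ to the graded algebra $\cR$ with $\cR\wt{m}=C_\ast(B\GL_m(F),\q)$. Let $\cU$ be
the value at $\bR$ of the left adjoint of $\bP$. Thus
\[
\Map(\cR,A)\simeq\Map(\bR,\bM(A)),\qquad \Map(\cU,A)\simeq\Map(\bR,\bP(A)).
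\]
The constant term $f\mapsto f(0)$ is a map of graded monoids $\bP(A)\arr\bM(A)$. It induces a
map $e:\cR\arr\cU$.

The groups $\pi_d\,Q\cR\wt{n}$ are the rational $E_\infty$-homology groups of the general linear
groups of $F$. The following is the rational form of \cite[Theorems A and B]{gkrw}.

\begin{thm}[Galatius, Kupers, Randal-Williams]\label{vanishing}
If $n\ge2$ and $d\le 2n-2$, then $\pi_d\,Q\cR\wt{n}=0$.
\end{thm}

We now transfer this to $\cU$. The filtration in the proof is modelled on the rank filtration of
Rognes \cite{rognes1992}.

\begin{prp}\label{universal}
\par {\rm (i)} For $n\ge2$, the complex $Q\cU(n)$ has cohomology only in degrees $\le1$.
\par {\rm (ii)} For $n\ge1$, the map $H^i(Q\cR(n))\arr H^i(Q\cU(n))$ induced by $e$ is an
isomorphism for $i\ge1$.
\end{prp}
\begin{proof}
Let $M$ be a simplicial $\q$-vector space and let $1\le n\le k\le\infty$. We define a graded
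monoid $\bT_{n,k}(M)$. Its elements are the pairs $(m,x)$, where $m\ge0$ is the rank, $x\in M$,
and $x=0$ unless $n\le m\le k$. The product is
\[
(m,x)(m',x')=
\begin{cases}
(m+m',x+x') & \text{if } m+m'\le k,\\
(m+m',0) & \text{otherwise}.
\end{cases}
\]
If $A=\q\oplus M$ is the square-zero extension with $A\wt{n}=M$, then
\[
\bP(A)=\bT_{n,\infty}(M),\qquad \bM(A)=\bT_{n,n}(M),
\]
and the constant term is the evident projection between them. By adjunction,
\[
\begin{array}{l}
\vspace{1.5mm}
\Map(\bR,\bT_{n,\infty}(M))\simeq\Map(Q\cU\wt{n},M),\\
\Map(\bR,\bT_{n,n}(M))\simeq\Map(Q\cR\wt{n},M).
\end{array}
\]

(i) The monoid $\bT_{n,\infty}(M)$ is the limit of the tower of the $\bT_{n,k}(M)$. The fibre of
$\bT_{n,k}(M)\arr\bT_{n,k-1}(M)$ over the zero section is $\bT_{k,k}(M)$.

Let $n\ge2$ and suppose that $\pi_dM=0$ for $d\ge2n-1$. By Theorem \ref{vanishing}, the space
$\Map(Q\cR\wt{k},M)$ is contractible for every $k\ge n$. By induction on $k$ and passage to the
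limit, $\Map(Q\cU\wt{n},M)$ is contractible. Taking $M=\tau_{\le 2n-2}\,Q\cU\wt{n}$, we find that
$\pi_d\,Q\cU\wt{n}=0$ for $d\le2n-2$. This is (i).

(ii) The fibre of $\bT_{n,\infty}(M)\arr\bT_{n,n}(M)$ over the zero section is
$\bT_{n+1,\infty}(M)$, naturally in $M$. By the Yoneda lemma we get a cofibre sequence
\[
Q\cR\wt{n}\overset{e}{\larr} Q\cU\wt{n}\larr Q\cU\wt{n+1}.
\]
By (i), the last term has no homotopy groups $\pi_d$ with $d\le 2n$. So $e$ is an isomorphism on
$\pi_d$ for $d\le 2n-1$.
\end{proof}

In weight one we have $\pi_d\,Q\cR\wt{1}=H_d(F^\ast,\q)$. So there is exactly one generator of
degree greater than one, namely the class $\sigma\in\pi_0\cR\wt{1}$ of the base point. Put
\[
\cR'=\cR\otimes_{\q[\sigma]}\q,\qquad \cU'=\cU\otimes_{\q[\sigma]}\q .
\]
Both algebras are generated in degrees $\le1$. The Goncharov Lie coalgebra of \cite{krs1} is
\[
\cG:=L(\cR'),\qquad \cG_n=\pi_{2n-1}\,Q\cR\wt{n}.
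\]
By Proposition \ref{universal}(ii), the map $e$ induces an isomorphism $\cG\simeq L(\cU')$. Lemma
\ref{quotient} now gives maps
\begin{equation}\label{tautological}
\cU\larr\cU'\larr C(\cG).
\end{equation}
Their composite is a theory of Chern classes with values in $C(\cG)$, natural in $F$. We denote
its Chern character by $\ch^\cG$.

\section{Chern classes in motivic cohomology}

Here we show that the motivic Chern classes form a theory in the above sense, and that this theory
is compatible with multiplication by scalars.

Let $\Gamma=BF^\ast$, regarded as a simplicial abelian group. It is the groupoid of one dimensional
$F$-vector spaces. It acts on the graded monoid $\bR$ by tensor product, that is, through the maps
\[
F^\ast\times\GL_m(F)\arr\GL_m(F),\qquad (a,g)\mapsto ag .
\]
As a simplicial ring, $\Lambda$ is the symmetric algebra on $\Lambda\wt{1}=\Gamma\otimes\q$. So for a
$\Lambda$-algebra $A$ we have a homomorphism $\ell:\Gamma\arr A\wt{1}$. We let $\Gamma$ act on
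$\bP(A)$ and on $\hat A$ by
\[
(\gamma f)(z)=f(z+\ell(\gamma)),\qquad \gamma a=e^{\ell(\gamma)}a.
\]
These are actions by monoid automorphisms, and $\ch:\bP(A)\arr\hat A$ commutes with them.

An \emph{equivariant theory} is a $\Gamma$-equivariant map of graded monoids $\bR\arr\bP(A)$.
Equivalently, it is a homotopy fixed point of $\Gamma$ on $\Map(\bR,\bP(A))$. For an equivariant
theory $c$, the map of spectra $\ch^c:K(F)\arr\hat A$ is $\Gamma$-equivariant.

We need the following standard facts (see \cite{mvw}, \cite{bloch1986}, \cite{levine1994},
\cite{riou2010}).
\begin{itemize}
\item[(a)] For a smooth $F$-scheme $X$, the rational motivic cohomology of $X\times B\GL_1^m$ is the
polynomial ring over that of $X$ on the $m$ first Chern classes. Restriction identifies the cohomology
of $X\times B\GL_m$ with the subring of symmetric polynomials.
\item[(b)] There is a natural map of spectra
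$\ch:K(X)\arr\prod_nR\Gamma(X,\q(n))[2n]$ which takes a line bundle $L$ to $e^{c_1(L)}$. It induces
isomorphisms
\[
K_d(F)_\q\simeq\bigoplus_nH^{2n-d}(F,\q(n)).
\]
\end{itemize}

\begin{prp}\label{motivic}
There is an equivariant theory $c:\bR\arr\bP(\cN)$ whose rank one part is
$\ell:\Gamma\arr\cN\wt{1}$, and for which $\ch^c$ is homotopic to the Chern character of {\rm (b)}. In
particular $\ch^c:K(F)\otimes\q\arr\hat\cN$ is an equivalence.
\end{prp}
\begin{proof}
We work with presheaves of spaces on smooth $F$-schemes. Let $\underline{\bR}=\coprod_mB\GL_m$ be the
presheaf of vector bundles. Let $\underline{\cN}$ be the presheaf of graded algebras with
\[
\underline{\cN}\wt{n}=\tau_{\ge0}\big(R\Gamma(-,\q(n))[2n]\big),\qquad n\ge1 .
\]
Let $\bE$ be the free graded monoid on $B\GL_1$, placed in rank one. Then
$\bE_m=(B\GL_1^m)_{h\Sigma_m}$, and direct sum gives a map $\bE\arr\underline{\bR}$.

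Localize the category of graded presheaves at the maps
\[
X\times\bE_m\larr X\times B\GL_m,
\]
for all smooth $X$ and all $m$, placed in all gradings. This family is stable under shifts of the grading
and under products with representable presheaves. Hence the localization is symmetric monoidal
\cite[Proposition 2.2.1.9]{lurie}. It turns $\bE\arr\underline{\bR}$ into an equivalence.

By (a), the above maps induce isomorphisms in rational motivic cohomology. So a graded presheaf is local
if each of its components is a product of presheaves $\underline{\cN}\wt{n}$. It follows that for an
$E_\infty$-monoid $Y$ with such components, restriction to rank one is an equivalence
\begin{equation}\label{splitting}
\Map(\underline{\bR},Y)\overset{\sim}{\larr}\Map(\bE,Y)\simeq\Map(B\GL_1,Y_1).
\end{equation}

First take $Y=\bP(\underline{\cN})$, so that $Y_1=\underline{\cN}\wt{1}$. The group $\Gamma$ acts on
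$\underline{\bR}$ and on $Y$, and restriction to rank one commutes with these actions. Since
$\z(1)[2]=\mathbb{G}_m[1]$, the first Chern class $c_1:B\GL_1\arr\underline{\cN}\wt{1}$ is the
rationalization map. It is a homomorphism and it extends $\ell$, so it is $\Gamma$-equivariant. By
\eqref{splitting} it extends to an equivariant map $\underline{\bR}\arr\bP(\underline{\cN})$. Let $c$ be
the value of this map at ${\rm Spec}\,F$.

Next take $Y=\mathbb{N}\times\prod_{n\ge1}\underline{\cN}\wt{n}$, under addition. The Chern character of
our extension and the Chern character of (b) are both maps of graded monoids $\underline{\bR}\arr Y$. On
$B\GL_1$ both are $e^{c_1}$. By \eqref{splitting} they are homotopic.
\end{proof}

We can now prove the universal property of $\ch^\cG$.

\begin{thm}\label{goncharov}
Let $F$ be an infinite field. The homomorphisms
\[
\ch^\cG_n:K_{2n-i}(F)\larr H^i(\cG)_n
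\]
are natural in $F$ and have the following properties.
\par {\rm (i)} Let $r:\cN\arr A$ be a map to a connected graded algebra. Then there is a map
$\rho:C(\cG)\arr A$ such that $\rho\circ\ch_n^\cG=r\circ\ch_n$ for all $n$ and $i$.
\par {\rm (ii)} If $F$ satisfies the Beilinson--Soul\'e conjecture, then $\ch_n^\cG$ identifies the weight
$n$ part $H^i(F,\q(n))$ of $K_{2n-i}(F)_\q$ with a direct summand of $H^i(\cG)_n$.
\end{thm}
\begin{proof}
The theory $c$ of Proposition \ref{motivic} is classified by a map $\cU\arr\cN$. Since
$\pi_0\cN\wt{1}=0$, this map factors through $\cU'$. By Lemma \ref{quotient}, the composite
$\cU'\arr\cN\arr A$ factors through a map $\rho:C(\cG)\arr A$. Thus $\rho$ carries the theory
\eqref{tautological} to $r\circ c$, and (i) follows from the naturality of the Chern character.

For (ii) take $A=\cN$ and $r={\rm id}$. Then $\rho\circ\ch_n^\cG=\ch_n$, which is an isomorphism on the
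weight $n$ part.
\end{proof}

\begin{exa}
Part (i) does not need the Beilinson--Soul\'e conjecture. Let $F$ be finitely generated, and let $p$ be a
prime invertible in $F$. Continuous Galois cohomology $H^i(F,\q_p(n))$ vanishes for $i\le0<n$. Take for
$A\wt{n}$, $n\ge1$, the connective cover of $R\Gamma(F,\q_p(n))[2n]$. We see that all the \'etale regulators
$K_{2n-i}(F)\arr H^i(F,\q_p(n))$ factor through $H^i(\cG)_n$. The same argument applies to absolute Hodge
cohomology when $F$ is the function field of a complex variety.
\end{exa}

\section{The kernel and the cokernel of $H^i(\cM(n))\arr H^i(F,\q(n))$}

For a weight graded dg $\Lambda$-module $N$, concentrated in weights $\ge0$, put
\[
\bar N=\q\otimes_\Lambda N .
\]
The Koszul resolution of $\q$ gives a finite filtration of $\bar N(w)$ with quotients
\begin{equation}\label{filt1}
\Sym^a(\fq)\otimes N(w-a),\qquad a\ge0,
\end{equation}
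where $\Sym^a(\fq)$ lies in degree zero. Conversely, filter a semi-free resolution of $N$ by the powers of the
augmentation ideal of $\Lambda$. This gives a finite filtration of $N(n)$ with quotients
\begin{equation}\label{filt2}
(\ext^a\fq)[-a]\otimes\bar N(n-a),\qquad a\ge0 .
\end{equation}

\begin{prp}\label{onto}
The maps $\cM\arr\cN$ and $\bar\cM\arr\bar\cN$ are surjective on cohomology.
\end{prp}
\begin{proof}
By Proposition \ref{universal}(i) and \eqref{fibre}, Lemma \ref{lifting} applies to $B=\cU$ and to
$\cM\arr\cN$. Therefore
\[
\Map(\bR,\bP(\cM))\larr\Map(\bR,\bP(\cN))
\]
is an equivalence. It is $\Gamma$-equivariant, because $\cM\arr\cN$ is a map of $\Lambda$-algebras. So it
induces an equivalence on homotopy fixed points, and the theory $c$ of Proposition \ref{motivic} lifts to an
equivariant theory $\tilde c$ with values in $\cM$. We obtain $\Gamma$-equivariant maps of spectra
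\[
K(F)\otimes\q\overset{\ch^{\tilde c}}{\larr}\hat\cM\larr\hat\cN
\]
whose composite is an equivalence. Hence both $\hat\cM\arr\hat\cN$ and the induced map of homotopy orbits
$\hat\cM_{h\Gamma}\arr\hat\cN_{h\Gamma}$ are surjective on homotopy groups. The first of these statements is
the claim for $\cM\arr\cN$.

It remains to identify the homotopy orbits. Let $A$ be one of $\Lambda$, $\cM$ and $\cN$. Then
$\pi_dA\wt{n}=0$ for $d<n$, so $\bigoplus_nA\wt{n}\arr\hat A$ is an equivalence. The action of $\Gamma$ on
$\hat A$ comes from the map of augmented simplicial rings
\[
\q[\Gamma]\larr\hat\Lambda,\qquad\gamma\mapsto e^{\ell(\gamma)} .
\]
On both sides the homotopy ring is the exterior algebra on $\pi_1=\fq$, and the map is the identity on
$\pi_1$. So it is an equivalence. Thus, naturally in $A$,
\[
\hat A_{h\Gamma}=\q\otimes_{\q[\Gamma]}\hat A\simeq\q\otimes_{\hat\Lambda}\hat A
\simeq\bigoplus_w\bar A(w)[2w].
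\]
The map $\bar\cM\arr\bar\cN$ preserves weights, so it is surjective on cohomology in each weight.
\end{proof}

By this proposition, the kernel of $\theta^{i,n}$ is $H^i(\Phi(n))$, and $H^j(\bar\Phi)$ embeds in
$H^j(\bar\cM)$. So we must bound the cohomology of $\bar\cM$. Since $\cM$ is semi-free over $\Lambda$, the
algebra $\bar\cM$ is the quotient of $\cM$ by the generators of weight one. It is free on generators of weight
$\ge2$ and degree $\le1$. Therefore
\begin{equation}\label{easy}
\bar\cM^j(w)=0\quad\text{for } w<2j .
\end{equation}

To gain two more weights we use the description of $\cG$ given in \cite{krs1}. There are elements
$\Cor(x_0,\dots,x_n)\in\cG_n$, for $x_0,\dots,x_n\in F$, which are taken to be zero when all $x_i$ are equal.
For $x_0\ne x_1$, the element $\Cor(x_0,x_1)$ is the class of $x_1-x_0$ in $\cG_1=\fq$. Up to a sign
convention, the cobracket is
\begin{equation}\label{cobracket}
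\begin{split}
\delta\,\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\,
&\Cor(x_j,x_{j+1},\dots,x_{j+i})\\
&\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}),
\end{split}
\end{equation}
with indices modulo $n+1$. In weight two $\Cor(x_0,x_1,x_2)$ is alternating in its arguments, and the elements
$[x]:=\Cor(0,1,x)$, $x\ne0,1$, span $\cG_2$. In particular $\delta[x]=x\wedge(1-x)$.

\begin{lem}\label{weight4}
The component $\cL_4\arr\ext^2\cL_2$ of the cobracket is surjective.
\end{lem}
\begin{proof}
The theory $\tilde c$ is classified by a map $\cU\arr\cM$. It factors through $\cU'$, since $\pi_0\cM\wt{1}=0$.
Applying $L$ gives a map of Lie coalgebras $\cG\arr\cL$. In weight one this is the identity of $\fq$.

We claim that $\cG_2\arr\cL_2$ is surjective. By \eqref{fibre}, the group
$H^2(\cM(2))=\ext^2\fq/\delta\cL_2$ embeds in $K_2^M(F)_\q$. So $\delta\cL_2$ is spanned by the elements
$x\wedge(1-x)$, that is, $\delta\cL_2=\delta\cG_2$. The kernel of $\delta$ on $\cL_2$ is
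$H^1(\cM(2))\simeq H^1(F,\q(2))$. Each of its elements is a value of $\ch_2^{\tilde c}$ on $K_3(F)_\q$, so it
comes from $H^1(\cU'(2))$. By the naturality in Lemma \ref{quotient}, it comes from $\cG_2$. This proves the claim.

It now suffices to show that $\cG_4\arr\ext^2\cG_2$ is surjective. Apply \eqref{cobracket} to
$(x_0,\dots,x_4)=(0,0,x,1,y)$, and keep the terms with $i=2$. For $j=0,1,2,4$ one of the two factors has a repeated
argument and vanishes. The remaining term is
\[
\Cor(1,y,0)\wedge\Cor(1,0,x)=[x]\wedge[y].
\]
These elements span $\ext^2\cG_2$.
\end{proof}

\begin{lem}\label{range}
If $j\ge3$ and $w\le2j+1$, then $H^j(\bar\cM(w))=0$.
\end{lem}
\begin{proof}
A monomial of degree $j$ in $\bar\cM$ has at least $j$ factors, each of weight at least two. If its weight is at most
$2j+1$, then it has exactly $j$ factors and all of them have degree one. Moreover they all have weight two, except
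possibly for one of weight three. As $j\ge3$, the monomial can be written as $xyu$, where $x,y\in\cL_2$ and $u$ is a
product of generators of weight two or three.

These generators are cocycles in $\bar\cM$, because $\bar\cM$ has no decomposable elements of weight less than four.
The degree two part of $\bar\cM(4)$ is $\ext^2\cL_2$. So by Lemma \ref{weight4} there is $v\in\cL_4$ with $dv=xy$ in
$\bar\cM$. Then $xyu=d(vu)$.
\end{proof}

We are ready for the main theorem.

\begin{thm}\label{main}
Let $F$ be an infinite field. The map
\[
\theta^{i,n}:H^i(\cM(n))\larr H^i(F,\q(n))
\]
is surjective for all $i$ and $n$. It is bijective if $i\le2$ or $i\ge n-4$. In particular it is bijective for all $i$
when $n\le7$.
\end{thm}
\begin{proof}
Surjectivity is contained in Proposition \ref{onto}. It shows also that $\ker\theta^{i,n}=H^i(\Phi(n))$. Suppose that
this group is not zero. By \eqref{filt2} there is an $a\ge0$ such that
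\[
H^j(\bar\Phi(w))\ne0,\qquad j=i-a,\quad w=n-a .
\]
By \eqref{fibre} and \eqref{filt1}, the complex $\bar\Phi$ has no cohomology in degrees $\le2$. So $j\ge3$, and hence
$i\ge3$. By Proposition \ref{onto}, the group $H^j(\bar\Phi(w))$ embeds in $H^j(\bar\cM(w))$. Lemma \ref{range} gives
$w\ge2j+2$. Therefore
\[
n-i=w-j\ge j+2\ge5 .
\]
So the kernel can be nonzero only when $3\le i\le n-5$, which forces $n\ge8$.
\end{proof}

\begin{rem}
The formula \eqref{cobracket} enters only through Lemma \ref{weight4}. Using \eqref{easy} in place of Lemma \ref{range},
the same proof gives surjectivity for all $i$ and $n$, and bijectivity for $i\le2$ or $i\ge n-2$. This covers all weights
$n\le5$.
\end{rem}

\begin{cor}\label{consequences}
Let $F$ be an infinite field.
\par {\rm (i)} In weights $\le7$, the bar construction of $\cN$ has no cohomology in positive degrees.
\par {\rm (ii)} Suppose that $F$ satisfies the Beilinson--Soul\'e conjecture. Then
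\[
\Ext^i_{\MT(F)}(\q(0),\q(n))\larr H^i(F,\q(n))
\]
is surjective for all $i$ and $n$, and bijective unless $3\le i\le n-5$. In particular, for every $n$, the weight $n$ part
of $K_{2n-2}(F)_\q$ is $\Ext^2_{\MT(F)}(\q(0),\q(n))$.
\par {\rm (iii)} If $H^j(\bar\cM)=0$ for all $j\ge3$, then all the maps $\theta^{i,n}$ are bijective. In particular, for a
field satisfying the Beilinson--Soul\'e conjecture, Goncharov's freeness conjecture implies the $K(\pi,1)$ conjecture.
\end{cor}
\begin{proof}
(i) By Theorem \ref{main}, the bar constructions of $\cM$ and $\cN$ agree in weights $\le7$. The cohomology of the bar
construction of $\cM$ is the free graded-commutative algebra on the generators of $\cM$, with degrees lowered by one. So it
lies in degrees $\le0$.

(ii) This is Theorem \ref{main}, together with the last paragraph of Section \ref{algebras}.

(iii) As in the proof of Theorem \ref{main}, the hypothesis gives $\bar\Phi\simeq0$. Hence $\Phi\simeq0$ by \eqref{filt2}.
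Under the Beilinson--Soul\'e conjecture we have $\bar\cM=C(\cL/\cL_1)$. This is the cochain complex of the ideal of elements
of weight $\le-2$ in the motivic Lie algebra of $F$. The freeness conjecture \cite{goncharov1994} says that this ideal is
free, so that $H^j(\bar\cM)=0$ for all $j\ge2$.
\end{proof}

\begin{exa}
Consider the weight four part $H^2(F,\q(4))$ of $K_6(F)_\q$. By Theorem \ref{main} it is isomorphic to $H^2(\cM(4))$. The
degree two part of $\cM(4)$ is
\[
(\cL_3\otimes\fq)\ \oplus\ \ext^2\cL_2\ \oplus\ \big(H^0(F,\q(2))\otimes\ext^2\fq\big).
\]
By Lemma \ref{weight4}, the middle component of any cocycle can be removed by subtracting a coboundary. So over every
infinite field, each class in $H^2(F,\q(4))$ is represented by a sum of products having a unit of $F$ as a factor. If $F$
satisfies the Beilinson--Soul\'e conjecture, then Theorem \ref{goncharov} and the computation in Lemma \ref{weight4} show that
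the class comes from a cocycle in $\cG_3\otimes\fq$.
\end{exa}

\begin{rem}
The first case left open by Theorem \ref{main} is the injectivity of $\theta^{3,8}$. The reason for the restriction is that
tensoring with a line preserves the rank, while tensoring with a larger vector space does not. So our argument makes the lifted
Chern character compatible with multiplication by units, but it does not show that it is a ring homomorphism.
\end{rem}

\end{document}
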